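\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Teo}[Def]{Theorem}
\newtheorem{TI}{Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Seshadri constants of very general Jacobians\\ and an effective Kouvidakis inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
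Lazarsfeld showed that the Seshadri constant of the Jacobian of a curve of genus $g$ is at most $\sqrt g$. We prove that equality holds for a very general curve if $g\ge 51$ or if $g\ge4$ is a square, and that the constant exceeds $\sqrt g-1/2$ for every $g\ge 9$. A curve on the Jacobian that violates the bound gives an unstable vector bundle, and from it a correspondence of unexpectedly low degree on the original curve. We exclude these correspondences by a refinement of Kouvidakis' inequality that is uniform in the valence.

\medskip
\noindent\textbf{Keywords} Seshadri constants, Jacobians, Bogomolov instability, correspondences, quasimonomial valuations

\noindent\textbf{Mathematics Subject Classification} 14C20, 14H40, 14K12
\end{abstract}

\section{Introduction}

This paper computes the Seshadri constant of the Jacobian $(J,\Theta)$ of a very general curve $C$ of genus $g$, for all $g$ outside an explicit finite set. By homogeneity the constant is the same at all points, namely
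\[
\varepsilon(\Theta)=\inf_{Z}\frac{\Theta\cdot Z}{\mult_0Z},
\]
where $Z$ runs over the irreducible curves through the origin.

R.~Lazarsfeld \cite{Laz} proved that $\varepsilon(\Theta)\le\sqrt g$ for every Jacobian, by restricting to the surface $C-C$. He also showed that the constant grows linearly in $g$ for very general principally polarized abelian varieties. This leaves the question of whether $\sqrt g$ is the true value for Jacobians. For a very general curve of genus $2$, $3$ or $4$ the value is $4/3$, $12/7$ or $2$, by work of A.~Steffens \cite{Ste}, Th.~Bauer and T.~Szemberg \cite{BS}, and J.~Kong \cite{Kong}; see also O.~Debarre \cite{Deb}.

For curves $Z$ contained in $C-C$, the inequality $\Theta\cdot Z\ge\sqrt g\,\mult_0Z$ is equivalent to a conjecture of A.~Kouvidakis on the nef cone of the symmetric square of $C$. He proved it when $g$ is a square \cite{Kou}. C.~Ciliberto and Kouvidakis \cite{CK} and J.~Ross \cite{Ross} deduced it for $g\ge10$ from Nagata's conjecture, which has recently been proved by OpenAI \cite{OAI}. Our task is to control all the other curves of $J$.

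\begin{TI}\label{main}
Let $(J,\Theta)$ be the Jacobian of a very general curve of genus $g$. If $g\ge51$, or if $g\ge4$ is a square, then
\[
\varepsilon(\Theta)=\sqrt g .
\]
For every $g\ge9$ one has $\sqrt g-\frac12<\varepsilon(\Theta)\le\sqrt g$.
\end{TI}

For nonsquare $g\ge 51$ the constant is therefore irrational, and no curve computes it. On abelian surfaces, by contrast, Seshadri constants are always rational \cite{Bau}. We do not determine the exact value for nonsquare $g$ with $5\le g\le 50$.

The proof has two parts. In section~\ref{sec:bundle} we attach to a curve $Z\subset J$ a rank two bundle on the product of $C\times C$ with the normalization of $Z$. Its discriminant has the sign that forces Bogomolov instability exactly when $\Theta\cdot Z<\sqrt g\,\mult_0Z$. As in I.~Reider's method \cite{Rei}, the destabilizing subsheaf gives an effective divisor, here on $C\times C$. This divisor does not violate Kouvidakis' inequality, but it comes within $(\sqrt g+1)/2$ of doing so. The second part shows that correspondences stay further away. We write $f_1,f_2$ for the fibre classes and $\Delta$ for the diagonal of $C\times C$.

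\begin{TI}\label{margin}
Let $C$ be a very general curve of nonsquare genus $g\ge10$. Let $D$ be a symmetric effective divisor on $C\times C$ which does not contain $\Delta$ and is numerically equivalent to $(k+m)(f_1+f_2)-m\Delta$, with $m\ge1$. Then
\[
k-m\sqrt g\ \ge\ \frac{\sqrt g-1}{2\sqrt g}\,\min\left\{\frac{k-m}{4},\ \frac{3g}{16}\right\}.
\]
\end{TI}

Kouvidakis' inequality says that the left hand side is nonnegative. As in \cite{CK} and \cite{Ross}, we degenerate $C$ to a rational nodal curve, so that $D$ becomes a plane curve with $g$ points of multiplicity $m$. We also keep track of the gluing conditions at the nodes. After two more degenerations, the $g$ points become a very general quasimonomial valuation in the sense of M.~Dumnicki, B.~Harbourne, A.~K\"uronya, J.~Ro\'e and T.~Szemberg \cite{DHKRS}, and the gluing conditions become singularities at two moving points. Section~\ref{sec:plane} bounds such singularities by the differentiation argument of L.~Ein and Lazarsfeld \cite{EL} and G.~Xu \cite{Xu}. Both theorems are then proved in section~\ref{sec:corr}.

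The ground field is $\C$, and we put $s=\sqrt g$ throughout.

\section{Preliminaries}

\subsection*{The square of a curve}

Let $C$ be very general of genus $g\ge4$, let $S=C\times C$, and let $\iota$ exchange the factors. A divisor is \emph{symmetric} if it is invariant under $\iota$. We use the following standard facts, for which see \cite{ACGH}. Every line bundle on $S$ has the form $(A\boxtimes A')(-m\Delta)$. If $C$ carries a $g^r_d$, then $g\ge(r+1)(g-d+r)$. In particular $C$ has no pencil of degree less than $g/2+1$.

The class $\delta=\Delta-f_1-f_2$ is orthogonal to $f_1$ and $f_2$, and $\delta^2=-2g$. Put
\[
D_{k,m}=k(f_1+f_2)-m\delta,\qquad N=s(f_1+f_2)-\delta=(s+1)(f_1+f_2)-\Delta .
\]
Every symmetric divisor has class $D_{k,m}$ for some integers $k,m$, and
\begin{equation}\label{numbers}
N\cdot D_{k,m}=2s(k-sm),\qquad N\cdot\Delta=2s(s+1).
\end{equation}

\begin{Teo}[\cite{Kou} for squares; \cite{CK}, \cite{Ross} and \cite{OAI} for $g\ge10$]\label{kouvidakis}
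If $g=4$ or $g\ge9$, then $N$ is nef.
\end{Teo}

\begin{Rem}\label{upper}
We recall Lazarsfeld's bound. The scheme-theoretic fibre of the difference map $S\to J$ over $0$ is $\Delta$, and $\Theta$ pulls back to $g(f_1+f_2)+\delta$. Hence $g(f_1+f_2)+\delta-\varepsilon(\Theta)\Delta$ is nef. Its square is $2(g-1)(g-\varepsilon(\Theta)^2)$, so $\varepsilon(\Theta)\le s$.
\end{Rem}

\begin{Lem}\label{BN}
If $D_{k,m}$ is the class of an effective divisor and $m\ge1$, then $k\ge gm/(m+1)$.
\end{Lem}

\begin{proof}
There are line bundles $A,A'$ of degree $k+m$ and a nonzero section $\sigma$ of $A\boxtimes A'$ vanishing to order at least $m$ along $\Delta$. For general $y$, the section $\sigma(\cdot,y)$ of $A$ is nonzero and vanishes to order at least $m$ at $y$. Thus $h^0(A)\ge m+1$, and $g\ge(m+1)(g-k)$.
\end{proof}

\subsection*{Quasimonomial valuations}

Let $(x,y)$ be local coordinates at a point $p$ of a smooth surface, and let $t\ge1$ be an integer. The monomial valuation $w$ with $w(x)=1$ and $w(y)=t$ depends only on $t$ and on the germ $y=0$. We call it the \emph{valuation of exponent $t$ along this germ}. Local intersection numbers satisfy
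\begin{equation}\label{local}
I_p(F,G)\ge w(F)\,w(G)/t .
\end{equation}

Given affine coordinates $(\alpha,\beta)$ on $\P^2$ and a series $\xi(\alpha)$ with $\xi(0)=0$ and $\xi'(0)\ne0$, we denote by $v_\xi$ the valuation of exponent $g$ along $\beta=\xi(\alpha)$ at the origin. It depends on a finite jet of $\xi$, and $v_\xi(\alpha)=v_\xi(\beta)=1$. The value $v_\xi(G)$ is the sum of the multiplicities of $G$ at the first $g$ infinitely near points of the germ. The maximum of $v_\xi$ on curves of a given degree is upper semicontinuous in the jet of $\xi$; see \cite[Section 2]{DHKRS}.

The next statement is a case of the Nagata type conjecture of \cite{DHKRS}. We claim no novelty for it. The proof follows the method of \cite{OAI}, explained by J.~Tevelev in \cite{Tev}, and is included because we need this precise form.

\begin{Pro}\label{nagata}
Let $g\ge10$ be a nonsquare and let $\xi$ be very general. Then $v_\xi(G)\le s\deg G$ for every plane curve $G$.
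\end{Pro}

\begin{proof}
Replacing $G$ by $3G$, we may assume $\deg G=3h$. By semicontinuity and a projective transformation, it suffices to find for each $h$ one smooth germ in $\P^2$ whose valuation of exponent $g$ is at most $3sh$ on all nonzero forms of degree $3h$. In local coordinates $(x,y)$, with $v(x)=1$ and $v(y)=g$, this asks that a basis of the forms be linearly independent modulo the ideal $\{v>3sh\}$. This is an open condition on a tuple of germs, so we may pass to limits.

Embed $E=\C/(\Z+\tau\Z)$ as a cubic $Q=0$ by theta functions of order three. The forms of degree $3h$ have a basis of products $Q^jP$, with $0\le j\le h$. Here $P=1$ if $j=h$. If $j<h$ and $n=9(h-j)$, then $P|_E$ runs through the functions
\[
\theta_a(z)=\sum_{i\equiv a\ (\mathrm{mod}\ n)}\exp\big(\pi\sqrt{-1}\,(\tau i^2/n+2iz)\big),\qquad a\in\Z/n .
\]
Put $\vartheta=s/3-1/2$. Near the point $z=-\vartheta\tau$ of $E$, extend $z$ and the trivialization of $\O(1)|_E$ to the plane, so that $(z,Q)$ are local coordinates. Substitute
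\[
z=-\vartheta\tau+x/(2\pi\sqrt{-1}),\qquad Q=\eta e^y .
\]
As $\eta\to0$, the function $\eta^{-j}Q^jP$ tends to $e^{jy}\theta_a$. As $\operatorname{Im}\tau\to\infty$, a suitable multiple of $\theta_a$ tends to $e^{ix}$, where $i\equiv a$ is the integer nearest to $n\vartheta$. This integer is unique because $\vartheta$ is irrational. The limit tuple thus consists of distinct functions $e^{ix+jy}$ with
\[
0\le j\le h,\qquad 3(s-3)(h-j)\le i\le 3s(h-j).
\]

Let $f=\sum_ie^{ix}f_i(y)$ be a nontrivial linear combination of them, and put $l=\min_i\ord_yf_i$. By Vandermonde's determinant, a nonzero sum of $r$ distinct exponentials vanishes at $0$ to order less than $r$. So if $\ord_yf_i=l$, the interval
\[
\frac{i}{3s}\le h-j\le\min\left\{h,\frac{i}{3(s-3)}\right\}
\]
has length at least $l$, that is, $s(s-3)l\le i\le3s(h-l)$. At most $3sh-gl+1$ integers $i$ satisfy this. The coefficient of $y^l$ in $f$ therefore has order at most $3sh-gl$ in $x$, and $v(f)\le3sh$.
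\end{proof}

\section{Curves on the Jacobian and unstable bundles}\label{sec:bundle}

In this section $g=4$ or $g\ge9$, so that $N$ is nef. Let $\varphi\colon Z\to J=\Pic^0(C)$ be the normalization of an irreducible curve through $0$. Put
\[
e=\deg\varphi^*\Theta,\qquad\Sigma=\varphi^{-1}(0),\qquad\mu=\deg\Sigma ,
\]
where $\Sigma$ is the scheme-theoretic fibre. Then $\mu$ is the multiplicity of the curve at $0$. Let $\cL$ be the pullback of a Poincar\'e bundle to $C\times Z$. It is trivial on $C\times\Sigma$, and $\cL^2=-2e$.

We first treat curves whose points are differences of effective divisors of small degree. Call a divisor on $C\times Z$ \emph{horizontal} if it contains no fibre $C\times\{z\}$.

\begin{Pro}\label{short}
Suppose that, up to a pullback from $Z$, we have $\cL\cong\O(A_1-A_2)$, where $A_1,A_2$ are effective of degree $k\le s$ over $Z$. Then $e\ge s\mu$.
\end{Pro}

\begin{proof}
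Discarding fibres and common components, we may assume that $A_1$ and $A_2$ are horizontal and have no common component. Since $\varphi$ is not constant, $k\ge1$.

The curve $C$ has no pencil of degree $k$, so the Abel--Jacobi map $C^{(k)}\to\Pic^k(C)$ is a closed embedding. The two maps $Z\to C^{(k)}$ defined by $A_1$ and $A_2$ therefore agree on the scheme $\Sigma$. So $A_1\cap A_2$ contains a subscheme of length $k\mu$, and
\[
A_1\cdot A_2\ge k\mu .
\]

Put $d_i=A_i\cdot(\{x\}\times Z)$. Let $A_{ij}$ be the effective $1$-cycle on $S$ obtained by pushing forward $A_i\times_ZA_j$. It has degree $k(d_i+d_j)$ on $f_1+f_2$ and degree $A_i\cdot A_j$ on $\Delta$. Hence
\[
N\cdot A_{ij}=(s+1)k(d_i+d_j)-A_i\cdot A_j .
\]
The diagonal of $A_i\times_ZA_i$ shows that $A_{ii}-d_i\Delta$ is effective. As $N$ is nef, \eqref{numbers} gives
\[
A_1\cdot A_2\le(s+1)k(d_1+d_2),\qquad A_i^2\le-2(s+1)(s-k)d_i .
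\]
It follows that
\[
e=A_1\cdot A_2-\tfrac12(A_1^2+A_2^2)\ \ge\ \Big(1+\frac{s-k}{k}\Big)A_1\cdot A_2\ \ge\ s\mu. \qedhere
\]
\end{proof}

\begin{Teo}\label{dichotomy}
Suppose that $e<s\mu$. Then $S$ carries a symmetric effective divisor $D$, not containing $\Delta$, of class $D_{k,m}$ with $m\ge1$, such that
\begin{gather}
s-e/\mu\ \le\ \frac{s}{s+1}\,\big(s(2m+1)-(2k-1)\big),\label{defect}\\
g(2m+1)^2-(2k-1)^2\ \le\ g-1.\label{pell}
\end{gather}
\end{Teo}

\begin{proof}
\emph{Step 1: the bundle.} On $S\times Z=C\times C\times Z$ put
\[
\cP=p_{13}^*\cL\otimes p_{23}^*\cL^{-1},\qquad\Gamma=\Delta\times Z+S\times\Sigma .
\]
The line bundle $\cP$ is canonically trivial on $\Delta\times Z$. A trivialization of $\cL$ on $C\times\Sigma$ is unique up to a unit on $\Sigma$, so $\cP$ is also canonically trivial on $S\times\Sigma$. The two trivializations agree on $\Delta\times\Sigma$, and they give an isomorphism $\cP|_\Gamma\cong\O_\Gamma$ compatible with $\iota^*\cP\cong\cP^{-1}$. Define
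\[
V=\ker\big(\cP\oplus\O\to\O_\Gamma\big),\qquad(\sigma_1,\sigma_2)\mapsto\sigma_1|_\Gamma-\sigma_2|_\Gamma .
\]
This is an extension of $\cP$ by $\O(-\Gamma)$. Since $\cP\cdot\Gamma$ is numerically trivial,
\[
c_1(V)^2-4c_2(V)\equiv\Gamma^2+\cP^2 .
\]
We use the same symbol for a class on $S$ and for its pullback. Then $\cP^2\cdot f_i=-2e$, $\cP^2\cdot\Delta=0$ and $\Gamma^2\cdot N=2\mu\,(\Delta\cdot N)$. Therefore
\begin{equation}\label{disc}
(\Gamma^2+\cP^2)\cdot N=4(s+1)(s\mu-e)>0 .
\end{equation}

\emph{Step 2: instability.} Since $N$ is nef, there is a very ample class $H$ on $S$ with $(\Gamma^2+\cP^2)\cdot H>0$. Let $Y\in|H|$ be smooth. By Bogomolov's theorem \cite{Bog}, $V|_{Y\times Z}$ has an invertible subsheaf $M$ such that $2M-c_1(V)$ has positive square and positive degree on ample classes. By the Hodge index theorem, this class has positive degree on the curves $\{y\}\times Z$. Thus $V|_{\{y\}\times Z}$ is unstable for general $y\in Y$.

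As $Y$ was arbitrary and semistability is an open condition, $V$ is unstable on the generic fibre of $S\times Z\to S$. Extend the maximal destabilizing subsheaf on that fibre to a saturated subsheaf of $V$. It is reflexive of rank one, hence a line bundle $\cD^{-1}$. Since $V$ has degree $-\mu$ on $\{y\}\times Z$, the degree $d$ of $\cD$ on this curve satisfies $2d<\mu$.

The inclusion is a section $(\sigma_1,\sigma_2)$ of $V\otimes\cD\subset(\cP\otimes\cD)\oplus\cD$ whose zeros have codimension at least two. So $W=c_2(V\otimes\cD)$ is an effective $1$-cycle, possibly zero. If one of the $\sigma_i$ were zero, the other would vanish on $S\times\Sigma$, giving $d\ge\mu$. Hence both are nonzero, and $d\ge0$.

\emph{Step 3: the divisor.} The pair $(\iota^*\sigma_2,\iota^*\sigma_1)$ also defines a saturated subsheaf of $V$ of degree $-d$ on the generic fibre. By uniqueness it is the same subsheaf, so $\operatorname{div}\sigma_1=\iota^*\operatorname{div}\sigma_2$.

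As $d<\mu$, there is a point $z\in\Sigma$ such that the common order of $\sigma_1$ and $\sigma_2$ along $S\times\{z\}$ is less than the multiplicity of $z$ in $\Sigma$. Divide both sections by that power of a local parameter at $z$. Because $\sigma_1=\sigma_2$ on $S\times\Sigma$, the quotients have the same nonzero restriction to $S\times\{z\}$. Its divisor $D$ is effective and symmetric. Let $D_{k,m}$ be its class, which is the class of $\cD$ on $S\times\{z\}$.

\emph{Step 4: the inequalities.} Put $\zeta=\Gamma-\cP-2\cD$, so that
\[
\zeta^2\equiv\Gamma^2+\cP^2+4W .
\]
Intersecting with the nef class $S\times\{z\}$ gives $(\Delta-2D)^2\ge\Delta^2$, which is \eqref{pell}.

For a smooth curve $Y\subset S$, the Castelnuovo--Severi inequality on $Y\times Z$ reads
\[
\zeta^2\cdot Y\le2(\mu-2d)\,\big((\Delta-2D)\cdot Y\big).
\]
The class $N$ is a limit of positive multiples of such curves, so the same holds with $N$ in place of $Y$. Using $W\cdot N\ge0$, \eqref{numbers} and \eqref{disc}, we obtain
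\[
0<4(s+1)(s\mu-e)\le4s(\mu-2d)\big(s(2m+1)-(2k-1)\big).
\]
Since $0<\mu-2d\le\mu$, this proves \eqref{defect}. It also shows that
\begin{equation}\label{close}
k-sm<\frac{s+1}{2}.
\end{equation}
In particular $N\cdot D<N\cdot\Delta$, so $D$ does not contain $\Delta$.

Finally, $k=D\cdot f_1\ge0$, so \eqref{close} excludes $m<0$. If $m=0$, then $k<s$. Restricting $\sigma_1$ and $\sigma_2$ to $C\times\{y\}\times Z$ for general $y\in C$ then puts us in the situation of Proposition~\ref{short}, which contradicts $e<s\mu$. Hence $m\ge1$.
\end{proof}

\begin{Cor}\label{half}
If $g=4$ or $g\ge9$, then $\varepsilon(\Theta)>s-\frac12$. If moreover $g$ is a square, then $\varepsilon(\Theta)=s$.
\end{Cor}

\begin{proof}
Suppose that $e<s\mu$, and put $\eta=s(2m+1)-(2k-1)$, with $k,m$ as in Theorem~\ref{dichotomy}. Then $\eta>0$ by \eqref{defect}, and $2k\ge g$ by Lemma~\ref{BN}. By \eqref{pell},
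\[
\eta\le\frac{g-1}{s(2m+1)+2k-1}<\frac{g-1}{2(2k-1)}\le\frac12 .
\]
Thus $e/\mu>s-\frac{s}{2(s+1)}$ for every curve, which gives the first claim. If $g$ is a square, then $\eta$ would be an integer strictly between $0$ and $1/2$. So no curve has $e<s\mu$, and Remark~\ref{upper} completes the proof.
\end{proof}

\section{A Nagata type inequality with two moving points}\label{sec:plane}

From now on $g\ge10$ is not a square. Fix a very general $\xi$ and write $v=v_\xi$. Let $\ell$ and $\ell'$ be the lines $\alpha=0$ and $\beta=0$. For an integer $t\ge1$ and points $a\in\ell$ and $b\in\ell'$ other than the origin, let $w_a$ and $w_b$ be the valuations of exponent $t$ along $\ell$ at $a$ and along $\ell'$ at $b$.

\begin{Pro}\label{moving}
Let $(a,b)\in\ell\times\ell'$ be very general. For every $t\ge1$ and every plane curve $G$ containing neither $\ell$ nor $\ell'$,
\[
(\deg G)^2-\frac{v(G)^2}{g}\ \ge\ \frac{2t-1}{4t^2}\,\big(w_a(G)+w_b(G)\big)^2 .
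\]
\end{Pro}

\begin{proof}
The triple $(\deg G,\,v(G),\,w_a(G)+w_b(G))$ is additive in $G$, and the inequality defines a convex cone of nonnegative triples. So we may assume that $G$ is reduced and irreducible. Put
\[
d=\deg G,\quad q=d^2-v(G)^2/g,\quad x=w_a(G),\quad x'=w_b(G),\quad X=x+x'.
\]
If $X=0$, apply Proposition~\ref{nagata}. Otherwise, exchanging the roles of $a$ and $b$ if necessary, we may assume that $x\ge1$ and that either $x'=0$ or $x\le x'$.

Let $m_1,\dots,m_g$ be the multiplicities of $G$ at the infinitely near points defining $v$. The discrete data $t,d,m_i,x,x'$ take countably many values, and $(a,b)$ is very general. So the triples $(G,a,b)$ with these data and with $G$ irreducible dominate $\ell\times\ell'$. After replacing our triple by a general one in a dominating family, we find a holomorphic family of forms $G_\lambda$ with the same data, in which $b$ is fixed and $a$ moves along $\ell$ with nonzero velocity. We may also assume that the order of $G_\lambda|_\ell$ at $a$ is constant.

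If $X=1$, B\'ezout's theorem for two members of the family gives $d^2\ge\sum m_i^2$. We have
\[
q=\Big(d^2-\sum m_i^2\Big)+\frac1g\sum_{i<j}(m_i-m_j)^2 .
\]
If the $m_i$ are not all equal, the second term is at least $(g-1)/g$. If they are all equal, the first term is a positive integer, because $g$ is not a square. In both cases $q\ge1/4\ge(2t-1)/4t^2$.

Now let $X\ge2$, and let $\dot G$ be the derivative of $G_\lambda$ at $\lambda=0$. Then
\[
v(\dot G)\ge v(G),\qquad w_b(\dot G)\ge x',\qquad w_a(\dot G)\ge x-1 .
\]
The order of $\dot G|_\ell$ at $a$ is exactly one less than that of $G|_\ell$, so $G$ does not divide $\dot G$. By B\'ezout's theorem and \eqref{local},
\[
q\ \ge\ I_a(G,\dot G)+I_b(G,\dot G)\ \ge\ \frac{x(x-1)+x'^2}{t}\ \ge\ \frac{X(X-1)}{2t}.
\]
This proves the claim when $X\ge2t$.

For $2\le X<2t$, note that $G$ and $\dot G$ both vanish to order at least $x-1$ on $\ell$ at $a$, and to order at least $x'$ on $\ell'$ at $b$. Hence $q\ge I_a+I_b\ge X-1$. The function $(X-1)/X^2$ decreases for $X\ge2$, so $X-1\ge(2t-1)X^2/4t^2$.
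\end{proof}

\section{Correspondences of low degree}\label{sec:corr}

Let $D$ be as in Theorem~\ref{margin}. By symmetry $\O(D+m\Delta)\cong A\boxtimes A$, with $\deg A=k+m$. The divisor $D+m\Delta$ is cut out by a tensor
\begin{equation}\label{tensor}
0\ne\sigma\in H^0(A)\otimes H^0(A),\qquad\iota^*\sigma=(-1)^m\sigma,\qquad\ord_\Delta\sigma\ge m .
\end{equation}
The sign is forced because the order along $\Delta$ is exactly $m$.

By semicontinuity and the properness of the relative Picard scheme, the existence of a pair $(A,\sigma)$ as in \eqref{tensor} is a closed condition in families of smooth curves. There are countably many pairs $(k,m)$ and $C$ is very general. So such a pair $(A,\sigma)$ exists on every smooth curve of genus $g$ over an algebraically closed extension of $\C$.

The next lemma is a version of the degeneration of \cite{CK} and \cite{Ross} which retains the gluing conditions.

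\begin{Lem}\label{nodal}
Let $p_1,q_1,\dots,p_g,q_g\in\C$ be distinct. There is a nonzero symmetric polynomial $F(x,y)$, of degree at most $k$ in each variable, such that $\bar\sigma=(x-y)^mF$ has the following properties for every $i$:
\begin{enumerate}
\item the polynomials $\bar\sigma(p_i,y)$ and $\bar\sigma(q_i,y)$ are linearly dependent;
\item $\bar\sigma$ has multiplicity at least $m$ at $(p_i,q_i)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $C_0$ be obtained from $\P^1$ by identifying each $p_i$ with $q_i$. Take a smoothing of $C_0$ with regular total space. After a finite base change we have a family over $R=\C[[\tau]]$, with local equation $uw=\tau^n$ at each node, whose generic fibre carries a pair $(A,\sigma)$. Extend $A$ to a reflexive sheaf $\cA$ on the total space.

At a node, the completion of $\cA$ is isomorphic to the fractional ideal $(1,\tau^{-\kappa}w)$ for some $0\le\kappa<n$. Its elements are the Laurent series $\sum_{a\in\Z}c_au^a$ with $c_a\in R$ and
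\[
\ord_\tau c_a\ge\psi(a):=\max\{0,-na-\kappa\}.
\]
Send such a series to
\[
\Big(\sum_{a\ge0}c_au^a,\ \sum_{b\ge0}\tau^{\kappa-nb}c_{-b}\,w^b\Big)\bmod\tau .
\]
This embeds the completion of $\cA/\tau\cA$ in $\C[[u]]\oplus\C[[w]]$. The image is defined by one linear relation between the two constant terms: they are equal if $\kappa=0$, and the second vanishes if $\kappa>0$. Thus $\cA/\tau\cA$ has colength $g$ in the direct image of a line bundle on $\P^1$. Comparing Euler characteristics shows that this line bundle is $\O(k+m)$.

Scale $\sigma$ to be a primitive element of $H^0(\cA)\otimes_RH^0(\cA)$. Its reduction $\bar\sigma$ is a nonzero section of $\O(k+m,k+m)$, with the symmetry and the vanishing stated in \eqref{tensor}. So $\bar\sigma=(x-y)^mF$ with $F$ as required, and the relations at the nodes give (1).

For (2), let $u$ be the coordinate on the branch through $p_i$. Use primes for the second factor, and expand
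\[
\sigma=\sum c_{j,j'}\,u^ju'^{\,j'},\qquad\ord_\tau c_{j,j'}\ge\psi(j)+\psi(j').
\]
Since $\ord_\Delta\sigma\ge m$, the series $(u'\partial_{u'})^r\sigma$ vanishes on $u'=u$ for $0\le r<m$. That is, for every $h$,
\begin{equation}\label{vandermonde}
\sum_{j+j'=h}(j')^r\,c_{j,j'}=0\qquad(0\le r<m),
\end{equation}
where the sums converge $\tau$-adically.

Suppose that $u^aw'^{\,b}$ occurs in $\bar\sigma$. This means that $\ord_\tau c_{a,-b}=nb-\kappa$. Take $h=a-b$. By \eqref{vandermonde} and Vandermonde's determinant, the least order of the $c_{j,j'}$ with $j+j'=h$ is attained at least $m+1$ times. This order is at most $nb-\kappa$, so every pair attaining it has $j,j'\ge-b$. There are only $a+b+1$ such pairs. Hence $a+b\ge m$.
\end{proof}

\begin{Lem}\label{collided}
For every $\xi$ with $\xi(0)=0$ and $\xi'(0)\ne0$, there is a nonzero $G\in\C[\alpha,\beta]$ of degree at most $k$ with $v_\xi(G)\ge gm$ and with the following property:
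\begin{equation}\label{support}
\text{if $\alpha^i\beta^r$ and $\alpha^{r'}\beta^{i'}$ occur in $G$ and $r+r'>k+m$, then $i+i'\ge g$.}
\end{equation}
\end{Lem}

\begin{proof}
We may assume that $\xi$ is a polynomial. Put $n=k+m$. Choose small distinct nonzero numbers $\alpha_1,\dots,\alpha_g$, and put $\beta_j=\xi(\alpha_j)$. For small $\rho\ne0$, apply Lemma~\ref{nodal} to
\[
p_j=\rho\alpha_j,\qquad q_j=1/(\rho\beta_j).
\]
Write $F=\Phi(1,x+y,xy)$ with $\Phi$ a form of degree $k$. Put $G_\rho=\Phi(\rho\beta,1,\rho\alpha)$, a nonzero polynomial of degree at most $k$. Up to sign, $(\rho\beta)^n\bar\sigma(\rho\alpha,1/\rho\beta)$ equals
\[
\widetilde G_\rho=(1-\rho^2\alpha\beta)^m(1+\rho^2\alpha\beta)^k\;G_\rho\Big(\frac{\alpha}{1+\rho^2\alpha\beta},\frac{\beta}{1+\rho^2\alpha\beta}\Big).
\]
So $\widetilde G_\rho$ has multiplicity at least $m$ at each $(\alpha_j,\beta_j)$.

Expand $\widetilde G_\rho=\sum_{r\le n}A_r(\alpha)\beta^r=\sum_{r\le n}B_r(\beta)\alpha^r$. Up to nonzero constants,
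\[
\bar\sigma(p_j,y)=\sum_rA_r(\alpha_j)\rho^{-r}y^{n-r},\qquad\bar\sigma(q_j,y)=\sum_rB_r(\beta_j)\rho^{-r}y^r .
\]
Their linear dependence gives
\[
A_r(\alpha_j)B_{r'}(\beta_j)=\rho^{2(r+r'-n)}A_{n-r'}(\alpha_j)B_{n-r}(\beta_j).
\]

Normalize $G_\rho$ to have norm one and let $\rho\to0$ along a suitable sequence. Then $G_\rho$ and $\widetilde G_\rho$ have a common nonzero limit of degree at most $k$. It has multiplicity at least $m$ at the points $(\alpha_j,\beta_j)$. So in its expansion in powers of $\beta-\xi(\alpha)$, the $l$-th coefficient is divisible by $\prod_j(\alpha-\alpha_j)^{m-l}$ for $l\le m$. Moreover, for this limit and for $r+r'>n$, the product $A_r(\alpha)B_{r'}(\xi(\alpha))$ is divisible by $\prod_j(\alpha-\alpha_j)$.

Now let all $\alpha_j$ tend to $0$ and take a second limit $G$. Then $v_\xi(G)\ge gm$, and $\ord A_r+\ord B_{r'}\ge g$ whenever $r+r'>n$. The latter is \eqref{support}.
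\end{proof}

\begin{proof}[Proof of Theorem~\ref{margin}]
Take $v,\ell,\ell',a,b$ as in Proposition~\ref{moving}. Choose new affine coordinates $(\alpha,\beta)$ with the same origin and axes, in which the line through $a$ and $b$ is at infinity. In these coordinates $v$ is again of the form $v_\xi$. Let $G$ be given by Lemma~\ref{collided}, regarded as a curve of degree $k$. Put
\[
\gamma=k-sm,\qquad h=k-m,\qquad c=\frac{2s\gamma}{s-1}.
\]
We have to show that $c\ge\min\{h/4,\,3g/16\}$. Suppose that this fails.

Write $G=\alpha^{n_1}\beta^{n_2}G_1$, with $G_1$ divisible by neither $\alpha$ nor $\beta$, and put $n=n_1+n_2$. Then $G_1$ is a curve of degree $k-n$ with $v(G_1)\ge gm-n$. Proposition~\ref{nagata} gives $gm-n\le s(k-n)$, that is, $0\le n\le c/2$. In particular $\gamma\ge0$, and $h-n$ and $g-n$ are positive.

Since $h=(s-1)m+\gamma$, we have $k^2-gm^2=2sm\gamma+\gamma^2\le ch$. Using $c\le h$, we obtain
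\begin{equation}\label{volume}
(k-n)^2-\frac{v(G_1)^2}{g}\ \le\ ch-2nh+n^2\ \le\ (c-n)(h-n).
\end{equation}

Let $t=\lceil(h-n)/(g-n)\rceil$. Local coordinates at $a$ are $1/\beta$ and $\alpha/\beta$, and the second is an equation of $\ell$. A monomial $\alpha^i\beta^r$ of $G_1$ therefore has $w_a$-value
\[
(k-n-i-r)+ti\ \ge\ \max\{k-n-r,\ ti\}.
\]
Likewise a monomial $\alpha^{r'}\beta^{i'}$ of $G_1$ has $w_b$-value at least $\max\{k-n-r',\,ti'\}$. By \eqref{support}, any two such monomials satisfy $r+r'\le k+m-n$ or $i+i'\ge g-n$. Hence
\[
w_a(G_1)+w_b(G_1)\ge\min\{h-n,\ t(g-n)\}=h-n .
\]
Proposition~\ref{moving} and \eqref{volume} now give
\[
\frac{2t-1}{4t^2}\,(h-n)\le c-n .
\]
If $t=1$, it follows that $h/4\le c$. If $t\ge2$, then $h-n>(t-1)(g-n)$ and $(2t-1)(t-1)/4t^2\ge3/16$, so $3g/16<c$. Both conclusions contradict our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
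By Remark~\ref{upper} and Corollary~\ref{half}, it remains to show that $\varepsilon(\Theta)\ge s$ for nonsquare $g\ge51$. If not, Theorem~\ref{dichotomy} gives a divisor $D$ to which Theorem~\ref{margin} applies, and $\gamma=k-sm<(s+1)/2$ by \eqref{close}.

For $s\ge\sqrt{51}$ we have $3s^2-19s-16>0$, and therefore
\[
\frac{2s\gamma}{s-1}<\frac{s(s+1)}{s-1}<\frac{3g}{16}.
\]
So Theorem~\ref{margin} forces $(s-1)m+\gamma=k-m\le8s\gamma/(s-1)$. Since $s>7$, this gives
\[
m\le\frac{(7s+1)\gamma}{(s-1)^2}<\frac{(7s+1)(s+1)}{2(s-1)^2}<6 .
\]
For $1\le m\le5$, however, Lemma~\ref{BN} gives
\[
\frac{\gamma}{s}\ \ge\ \frac{sm}{m+1}-m\ >\ \frac{m(6-m)}{m+1}\ \ge\ \frac56\ >\ \frac{s+1}{2s},
\]
a contradiction.
\end{proof}

\begin{Rem}
For nonsquare $g$ with $10\le g\le50$, Theorem~\ref{dichotomy} reduces the equality $\varepsilon(\Theta)=\sqrt g$ to a statement about the surface $C\times C$. It would suffice to exclude symmetric effective divisors of class $D_{k,m}$ with $m\ge1$ and
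\[
0<g(2m+1)^2-(2k-1)^2\le g-1
\]
which arise from a destabilizing subsheaf. Theorem~\ref{margin} is too weak to exclude all of them.
\end{Rem}

\end{document}
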